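\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\Sph{\mathbb S^{N-1}}
\newcommand\ff{\mathfrak f}
\newcommand\calL{\mathcal L}
\newcommand\calC{\mathcal C}
\newcommand\eps{\varepsilon}
\newcommand\diff{\mathrm d}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand{\thepart}{\Roman{part}}

\title[Free energy analyticity of the spin $O(N)$ model]{Free energy analyticity and Gibbs uniqueness for the spin $O(N)$ model in its entire massive regime}
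\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spin $O(N)$ model on $\Z^d$ for all $N\geq2$ and $d\geq1$, and determine where its free energy is jointly analytic in the temperature and the magnetic field. Analyticity fails exactly at the zero-field points with infinite susceptibility. At all other points the Gibbs measure is unique, the influence of arbitrary boundary conditions decays exponentially, and the measure is a factor of i.i.d.\ whose information clusters have exponential tails in volume. Together with the recent proofs of exponential decay in the plane, this shows that the two-dimensional model has no phase transition for any $N\geq3$.
D'Alimonte and Lammers obtained analyticity and the factor of i.i.d.\ for the disordered XY model by means of a monotone representation. We replace that representation by a Harnack inequality in the boundary condition, which comes from the Lee--Yang theorem.
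\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Preface}

\subsection{Regularity and decay of correlations}
A phase transition can be defined as a singularity of the free energy, as the end of exponential decay of correlations, or as the onset of sensitivity to boundary conditions. One expects these definitions to single out the same disordered phase of a homogeneous ferromagnet. Outside the perturbative regime this is hard to prove, because the two-point function is a single observable while analyticity involves cumulants of every order.

Ott~\cite{Ott1,Ott2} solved this problem for the Ising model by combining coupling from the past with a cluster expansion. D'Alimonte and Lammers~\cite{DL} solved it for the XY model. They proved that the zero-field free energy is analytic on $[0,\beta_c(d))$, where $\beta_c(d)$ is the threshold for exponential decay of the magnetisation in a box with constant boundary condition. Their main step is to show that the Gibbs measure is an \emph{exponential factor of i.i.d.} (EFIID).

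\subsection{The role of monotonicity}
These proofs sandwich a Glauber dynamic between a minimal and a maximal trajectory, as in~\cite{HarelSpinka}. They therefore need a monotone representation of the model. For the spin $O(N)$ model with general $N$, neither such a representation nor the Ginibre inequality is available. It is then unclear why decay of the spin two-point function should say anything about rotation-invariant observables such as the energy, or about boundary conditions that point in many directions.

\subsection{Background on the planar model}
The question is particularly relevant for $d=2$ and $N\geq3$. Polyakov's prediction that the two-point function decays exponentially at every temperature was recently proved by OpenAI~\cite{OpenAI} and by Ding, Huang and Yang~\cite{DHY}. The first work leaves aside rotation-invariant observables and uniqueness of the Gibbs measure. The second raises the problem of arbitrary boundary conditions~\cite[Remark~1.3]{DHY}. We settle these questions for every $N$, together with analyticity.

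\subsection{Background on the Lee--Yang theorem}
The Lee--Yang theorem is classical for $N\leq 3$, see~\cite{Dunlop,LiebSokal}, and was very recently extended to all $N$~\cite{LYa,LYb}. It is traditionally applied in a non-zero field, where it yields analyticity and decay of truncated correlations~\cite{LP,PL,FR}. We apply it mainly at zero field, with the \emph{boundary condition} as the complex variable. The magnetisation at the centre of a box is then a holomorphic function with non-negative real part. By Harnack's inequality, if it is small for one boundary condition then it is small for many others. This replaces stochastic domination.

\section{Main results}

Fix integers $N\geq2$ and $d\geq1$. A \emph{domain} is a finite subset of $\Z^d$, and $\Lambda_n:=(-n,n)^d\cap\Z^d$. Lattice distances are measured in the supremum norm. We split each spin $\sigma_x=(\sigma_x^1,\dots,\sigma_x^N)\in\Sph$ into its \emph{longitudinal} and \emph{transverse} parts,
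\[
 \sigma_x=(s_x,\tau_x)\in\R\times\R^{N-1}.
\]
Constants $c,C\in(0,\infty)$ may depend on $N,d,\beta,h$ and may change from line to line.

\subsection{Free energy of the spin \texorpdfstring{$O(N)$}{O(N)} model}

\begin{definition}[Spin $O(N)$ model]
Let $\Lambda$ be a domain and $\zeta:\Z^d\to\Sph$. The model with parameters $(\beta,h)\in\R^2$ and boundary condition $\zeta$ is the probability measure
\[
 \diff\mu^\zeta_\Lambda(\sigma)=\frac1{Z^\zeta_\Lambda}\exp\Big(\beta\sum_{xy}\sigma_x\cdot\sigma_y+h\sum_{x\in\Lambda}s_x\Big)\prod_{x\in\Lambda}\diff\sigma_x .
\]
The first sum runs over the nearest-neighbour edges meeting $\Lambda$, we set $\sigma=\zeta$ outside $\Lambda$, and $\diff\sigma_x$ is the uniform probability measure. The \emph{free energy}
\[
 \ff(\beta,h):=\lim_{n\to\infty}\frac1{|\Lambda_n|}\log Z^\zeta_{\Lambda_n}
\]
does not depend on $\zeta$ and is even in $h$.
\end{definition}

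\begin{definition}[Massive regime]
The \emph{susceptibility} is
\[
 \chi(\beta):=\limsup_{h\to0}\frac{2(\ff(\beta,h)-\ff(\beta,0))}{h^2}\in[0,\infty].
\]
A point $(\beta,h)\in\R_{\geq0}\times\R$ is \emph{massive} if $h\neq0$ or $\chi(\beta)<\infty$.
\end{definition}

\begin{theorem}[Analyticity of the free energy]\label{thm:analytic}
Let $\beta\geq0$ and $h\in\R$. The function $\ff$ is real analytic in a neighbourhood of $(\beta,h)$ if and only if $(\beta,h)$ is massive.

Moreover, let $(\beta,h)$ be massive, let $F_1,\dots,F_k$ be continuous local observables, and add all translates of $\sum_j\alpha_jF_j$ to the exponent of the density. Then the free energy is analytic in $\alpha\in\R^k$ near the origin.
\end{theorem}

For $N=2$ this contains the analyticity theorem of~\cite{DL} (whose normalisation differs from ours by an affine function of $\beta$), and adds a converse.

\begin{corollary}[XY model]\label{cor:XY}
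For $N=2$, the set of points of $\R_{\geq0}\times\R$ at which $\ff$ is not analytic equals $[\beta_c(d),\infty)\times\{0\}$.
\end{corollary}

\begin{corollary}[No phase transition in the plane]\label{cor:2D}
For $d=2$ and every $N\geq3$, all points of $\R_{\geq0}\times\R$ are massive. Thus $\ff$ is analytic, and the conclusions of Theorem~\ref{thm:EFIID} below hold, at every temperature and every field.
\end{corollary}

\subsection{The model is an exponential factor of i.i.d.}

\begin{definition}[EFIID, following~\cite{DL}]
A measure on $(\Sph)^{\Z^d}$ is an \emph{EFIID} if it is the law of $\varphi(X)$, where $X$ is an i.i.d.\ field on $\Z^d$ and $\varphi$ is a measurable translation-equivariant map with the following property. Each site $x$ lies in a random connected set whose cardinality has an exponential tail, uniformly in $x$. For every finite $L$, the event that this set equals $L$ is determined by $X|_L$, and on this event so is $\varphi(X)_x$.
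\end{definition}

\begin{theorem}[Uniqueness, mixing and EFIID]\label{thm:EFIID}
At every massive point there is exactly one Gibbs measure $\mu$, and it is an EFIID. For all domains $\Delta\subset\Lambda$ and all boundary conditions $\zeta$,
\begin{equation}\label{eq:WSM}
 \big\|\mu^\zeta_\Lambda|_\Delta-\mu|_\Delta\big\|_{\mathrm{TV}}\leq C\sum_{x\in\Delta}e^{-c\operatorname{dist}(x,\Lambda^c)} .
\end{equation}
\end{theorem}

Uniqueness holds among all Gibbs measures, periodic or not.

\begin{remark}[What is not proved]
For $d\geq3$ we do not prove sharpness, that is, that the susceptibility stays finite up to the onset of spontaneous magnetisation. For $d,N\geq3$ we do not prove that the open set $\{\chi<\infty\}$ is an interval. The converse in Theorem~\ref{thm:analytic} concerns joint analyticity. It says nothing about the one-variable function $\ff(\,\cdot\,,0)$ where $\chi=\infty$.
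\end{remark}

\section{Proof overview and article organisation}

\subsection{Organisation of the proof}
The proof has four steps.
\begin{itemize}
\item\textbf{Spatial mixing (Part~\ref{part:mixing}).}
Freeze the transverse parts of any set of spins in a box, at values that are typical for a reference Gibbs measure. Lemma~\ref{lem:mixing} says that the central spin is then almost independent of the boundary condition. We first prove this for boundary conditions covered by the Lee--Yang theorem, using Harnack's inequality. We then show that any other boundary condition is screened into one of those. This step is the core of the article.
\item\textbf{A freezing Glauber dynamic (Section~\ref{sec:glauber}).}
We resample boxes one after another, and keep the transverse part of the central spin fixed afterwards. Later updates then cannot undo the coalescence achieved by earlier ones.
\item\textbf{Space-time mixing (Section~\ref{sec:spacetime}).}
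At each site, one sweep of this dynamic forgets its input with high probability.
\item\textbf{Coarse-graining (Section~\ref{sec:efiid}).}
Coupling from the past~\cite{ProppWilson} then gives the proposition below.
\end{itemize}

Given $R\in\Z_{\geq1}$, tile $\Z^d$ by the cubes $Q_z:=Rz+\{0,\dots,R-1\}^d$. For $A\subset\Z^d$, write $Q_A:=\bigcup_{z\in A}Q_z$, and let $A^+$ be the set of points within distance one of $A$.

\begin{proposition}\label{prop:coding}
Fix a massive point and $K\geq2$. For arbitrarily large $R$, there exist an i.i.d.\ field $X$, a measurable translation-equivariant map $\varphi$, and random finite connected sets $\calL_z\ni z$ with the following properties, where $\calL_A:=\bigcup_{z\in A}\calL_z$.
\begin{enumerate}
\item The event $\{\calL_z=Y\}$ is determined by $X|_{Q_Y}$, and on this event so is $\varphi(X)|_{Q_z}$.
\item $\E[K^{|\calL_A|}]\leq C_K^{|A|}$ for every finite $A$, where $C_K:=2K^{3^d}$.
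\item For every $\zeta$ and all domains $\Delta\subset\Lambda$ with $\Delta\subset Q_A$, the total variation distance between $\mu^\zeta_\Lambda|_\Delta$ and the law of $\varphi(X)|_\Delta$ is at most $\PP[Q_{\calL_A}\not\subset\Lambda]$.
\end{enumerate}
\end{proposition}

\subsection{Proof of the main results conditional on Proposition~\ref{prop:coding}}

\begin{proof}[Proof of Theorem~\ref{thm:EFIID}]
Let $\mu$ be the law of $\varphi(X)$. It is an EFIID by (1) and (2). Since $\calL_z$ is connected, (2) and (3) give~\eqref{eq:WSM}. Gibbs measures exist by compactness, and on $\Lambda$ each of them is a mixture of the measures $\mu^\zeta_\Lambda$. By~\eqref{eq:WSM}, each of them equals $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
If $\ff$ is analytic near $(\beta,0)$, then $\chi(\beta)<\infty$ because $\ff$ is even in $h$. It remains to prove the second assertion, which includes variations of $\beta$ and $h$. We follow Ott's cluster expansion~\cite{Ott1,Ott2}.

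Take $K$ large, and take $R$ larger than the range of the $F_j$. For $\alpha\in\CC^k$, let $1+f_z$ be the exponential of the sum of the translates of $\sum_j\alpha_jF_j$ by the points of $Q_z$. Then $f_z$ depends on the spins in $Q_{\{z\}^+}$, and $|f_z|\leq C_K^{-3^d}$ for small $\alpha$. For a box $D$,
\[
 \Xi_D(\alpha):=\mu\Big[\prod_{z\in D}(1+f_z)\Big]=\sum_{Y}w(Y),\qquad
 w(Y):=\sum_{A\subset D\cap Y}\E\Big[\mathbf 1_{\calL_{A^+}=Y}\prod_{z\in A}f_z(\varphi(X))\Big].
\]
Each set $\calL_{\{z\}^+}$ is connected and contains $z$. Hence, by (1), the weight $w(Y)$ factorises over the connected components of $Y$. By (2),
\[
 |w(Y)|\leq\sum_{A\subset Y}C_K^{-3^d|A|}\,C_K^{|A^+|}K^{-|Y|}\leq(2/K)^{|Y|}.
\]
For $K$ large in terms of $d$, the Koteck\'y--Preiss theorem~\cite{KP} applies to this polymer model. It shows that $|D|^{-1}\log\Xi_D$ is holomorphic and bounded on a polydisc around the origin, uniformly in $D$. Since $\mu$ is a Gibbs measure, for real $\alpha$ this function converges to $R^d$ times the change in free energy. Vitali's theorem concludes the proof.
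\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:XY} and~\ref{cor:2D}]
Let $\mu_n$ be the zero-field measure on $\Lambda_{3n}$ with free boundary, and $\Sigma_n:=\sum_{x\in\Lambda_n}s_x$. The function $h\mapsto\mu_n[e^{h\Sigma_n}]$ is even and of exponential type. Its zeros are imaginary, by Proposition~\ref{prop:LY} and Hurwitz's theorem. As in~\cite{Newman}, it therefore has the form $\prod_j(1+h^2/a_j^2)$, which is at most $\exp(h^2\mu_n[\Sigma_n^2]/2)$ for real $h$. Hence
\[
 \chi(\beta)\leq\liminf_{n\to\infty}\frac1{|\Lambda_n|}\sum_{x,y\in\Lambda_n}\mu_n[s_xs_y].
\]
For $d=2$, $N\geq3$ and any $\beta$, the main theorems of~\cite{OpenAI} and~\cite{DHY} each give $\mu_n[\sigma_x\cdot\sigma_y]\leq Ce^{-c|x-y|}$ for all $n$ and $x,y\in\Lambda_n$. This proves Corollary~\ref{cor:2D}.

Now let $N=2$. Ginibre's inequality~\cite{Ginibre} bounds $\mu_n[\sigma_x\cdot\sigma_y]$ by $\mu^{e_1}_{\Lambda_r}[s_0]$ with $r=|x-y|$, so $\chi(\beta)<\infty$ for $\beta<\beta_c$. Conversely, if $\chi(\beta)<\infty$, then by analyticity $\chi(\beta')<\infty$ for some $\beta'>\beta$. By~\eqref{eq:WSM}, $\mu^{e_1}_{\Lambda_r}[s_0]$ decays exponentially at $\beta'$. It also does so below $\beta'$, by Ginibre's inequality. Thus $\beta<\beta_c$.
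\end{proof}

\part{The dynamic}

\section{Glauber dynamic}\label{sec:glauber}

\subsection{Statement of the spatial mixing estimate}
Let $B\subset\Lambda$, and let $t=(t_x)_{x\in B}$ be points in the unit ball of $\R^{N-1}$. We write $\mu^\zeta_{\Lambda,t}$ for $\mu^\zeta_\Lambda$ conditioned on $\tau|_B=t$. Explicitly, the a priori measure at each $x\in B$ becomes the uniform measure on the two points $(\pm\sqrt{1-|t_x|^2},t_x)$. We call such a spin \emph{frozen}. Its sign remains random.

\begin{lemma}[Spatial mixing of the Gibbs measure]\label{lem:mixing}
At every massive point there exist a translation-invariant Gibbs measure $\mu$ and a constant $c>0$ such that the following holds for all large $m$, with
\[
 n:=m^{d+2},\qquad\eps:=e^{-cm}.
\]
For each $B\subset\Lambda_{2n}$ there is a measurable set of \emph{regular} values $t$ of $\tau|_B$, and a probability kernel $t\mapsto\pi_t$, such that
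\begin{enumerate}
\item $\mu[\tau|_B\text{ is regular}]\geq1-\eps$;
\item $\mu^\zeta_{\Lambda_{2n},t}[\sigma_0\in\cdot\,]\geq(1-\eps)\pi_t$ for every regular $t$ and every boundary condition $\zeta$.
\end{enumerate}
\end{lemma}

The lemma is proved in Part~\ref{part:mixing}. In this part we assume it and prove Proposition~\ref{prop:coding}. Turning a minorisation such as (2) into exact coalescence is the multigamma coupling of~\cite{MurdochGreen}, used for random fields in~\cite{HaggstromSteif,Spinka}. Building a state patch by patch is reminiscent of~\cite{BK}.

\subsection{Construction of the dynamic}
We record each spin as a pair consisting of $\tau_x$ and the sign of $s_x$. A \emph{sweep} has two stages, each of $M:=n^{d+1}$ rounds. In each round, every site tosses a coin with success probability $(8n+1)^{-d}$. A site is \emph{selected} if it has the only success within distance $4n$. The boxes $x+\Lambda_{2n}$ around the sites selected in one round are disjoint and non-adjacent.

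\emph{Transverse stage.} When $x$ is selected for the first time, let $B$ be the set of sites of $x+\Lambda_{2n}$ that were selected earlier in the stage, and let $t:=\tau|_B$. Resample the box from $\mu^\zeta_{x+\Lambda_{2n},t}$, where $\zeta$ is the current configuration. If $t$ is regular, we do this in the following way. We toss a coin with success probability $1-\eps$. On success we draw $\sigma_x$ from $\pi_t$, without looking at $\zeta$. On failure we draw it from the residual measure in Lemma~\ref{lem:mixing}(2). We then draw the rest of the box given $\sigma_x$. Note that $\tau_x$ does not change again during the sweep.

\emph{Sign stage.} Given $\tau$, the signs form a ferromagnetic Ising model. Whenever $x$ is selected, we resample the signs in $x+\Lambda_{2n}$ given everything else. We draw them one at a time using uniform variables, so that the result is increasing in the signs outside the box.

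All randomness is drawn from i.i.d.\ variables attached to the sites, in a translation-equivariant way. The selection is independent of the spins, and every update is a heat-bath update. Hence every round preserves $\mu$, even conditionally on the selection. One round propagates information by at most $8n$. Thus the output of a sweep at $x$ is a function of the input and the randomness within distance
\[
 R:=16nM.
\]

\section{Space-time mixing}\label{sec:spacetime}

\begin{lemma}\label{lem:spacetime}
For each site $x$ there is an event, determined by the randomness of the sweep within distance $R$ of $x$, on which the output at $x$ does not depend on the input. Its probability is at least $1-Ce^{-cm}$.
\end{lemma}

\begin{proof}
Recursively, call the transverse update of a site \emph{clean} if the updates of all sites of its set $B$ were clean, its value $t$ is regular, and its coin is a success. By induction, neither cleanliness nor the spin drawn by a clean update depends on the input. Both are determined by the randomness within distance $R/2$.

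We use the event that
\begin{itemize}
\item every site within distance $R/2$ of $x$ has a clean transverse update, and
\item the sign stage gives the same sign at $x$ when started from all plus and from all minus.
\end{itemize}
It has the required measurability. On it, the output at $x$ is independent of the input, because the sign stage is monotone.

Since the event does not involve the input, we may estimate its probability using an independent input with law $\mu$. If the first condition fails, then some site within distance $R$ of $x$ is never selected, or sees an irregular $t$, or has a failed coin. For a given site, these have probabilities at most $e^{-cn}$, $\eps$ and $\eps$. As $R$ is polynomial in $m$, a union bound suffices.

For the second condition, fix the selection and the field $\tau$ at the end of the first stage. Except with probability $\eps+e^{-cn}$, the restriction $t$ of $\tau$ to $x+\Lambda_{2n}$ is regular and $x$ is selected in the sign stage. Put $p:=(1-\eps)\pi_t[s>0]$. Just after the box around $x$ is updated, the sign at $x$ is plus with probability in $[p,p+\eps]$, whatever the initial signs were.

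We finish with the censoring argument of~\cite{PeresWinkler}. Only finitely many updates matter, so we may work with a finite Ising model. Started from all plus, the law of the signs has an increasing density with respect to the Ising measure. An update replaces this density by a conditional expectation. By the FKG inequality, the new density is again increasing and the new law is stochastically smaller. So the final sign at $x$ is plus with probability at most $p+\eps$. In the same way, started from all minus, it is plus with probability at least $p$. The two trajectories are ordered, so they differ at $x$ with probability at most $\eps$.
\end{proof}

\section{Construction of the EFIID}\label{sec:efiid}

\begin{proof}[Proof of Proposition~\ref{prop:coding}]
Let $X$ contain the randomness of independent sweeps, numbered $0,1,2,\dots$ backwards in time. Call $(z,i)$ \emph{bad} if the event of Lemma~\ref{lem:spacetime} fails in sweep $i$ at some site of $Q_z$. This depends only on the randomness of sweep $i$ in $Q_{\{z\}^+}$. Its probability $p_m$ tends to zero as $m\to\infty$.

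For finite $A$, set $A_0:=A$ and
\[
 A_{i+1}:=\{z\in A_i:(z,i)\text{ is bad}\}^+,\qquad\calL_A:=\bigcup_{i\geq0}A_i^+.
\]
Then $\calL_A=\bigcup_{z\in A}\calL_z$, and each $\calL_z$ is connected. Let $b_i$ be the number of $z\in A_i$ with $(z,i)$ bad, and $b:=\sum_ib_i$. We have $|A_{i+1}|\leq3^db_i$ and $|\calL_A|\leq3^d|A|+9^db$.

Put $K_1:=K^{9^d}$ and $T:=2^{3^d}K_1$, and take $m$ so large that $p_mT^{3^d}\leq1$. In one sweep, cubes whose indices agree modulo $3$ are bad independently. H\"older's inequality over the $3^d$ residue classes gives
\[
 \E[T^{b_i}\mid\text{sweeps }0,\dots,i-1]\leq(1+p_mT^{3^d})^{|A_i|}\leq2^{|A_i|}.
\]
Therefore $K_1^{b_0+\dots+b_{i-1}}2^{|A_i|}$ is a supermartingale, and $\E[K_1^b]\leq2^{|A|}$. This proves (2). It also shows that $A_i$ is almost surely empty for large $i$.

The output of sweep $i$ on $Q_{A_i}$ is determined by its input on $Q_{A_{i+1}}$ and by $X$ on $Q_{A_i^+}$. Apply the sweeps $i,i-1,\dots,0$ to an arbitrary configuration. Once $A_{i+1}$ is empty, the result on $Q_A$ depends neither on $i$ nor on that configuration. This defines $\varphi(X)$, which is equivariant because the sweeps are. The exploration reads $X$ only on $Q_{\calL_A}$, which gives (1).

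For (3), suppress all updates whose box is not contained in $\Lambda$. The resulting dynamic preserves $\mu^\zeta_\Lambda$. Start it from this measure at sweep $i$. If $A_{i+1}=\emptyset$ and $Q_{\calL_A}\subset\Lambda$, then its output equals $\varphi(X)$ on $Q_A$. Now let $i\to\infty$.
\end{proof}

\part{Spatial mixing}\label{part:mixing}

\section{The Lee--Yang property}

We need the Lee--Yang theorem with frozen spins and with transverse fields. For completeness we prove it in this form. The theorem for the $O(N)$ model itself is due to~\cite{LYa,LYb}.

A \emph{ferromagnet} consists of a finite set $V$, couplings $J_{xy}\geq0$, and a priori measures $\rho_x$, each of which is either uniform on $\Sph$ or that of a frozen spin. For complex fields $k_x=(k_x^1,k_x^\perp)\in\CC\times\CC^{N-1}$, put
\[
 Z(k):=\int\exp\Big(\sum_{\{x,y\}}J_{xy}\,\sigma_x\cdot\sigma_y+\sum_xk_x\cdot\sigma_x\Big)\prod_x\rho_x(\diff\sigma_x).
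\]
The dot product is bilinear. We write $\langle\,\cdot\,\rangle_k$ for the normalised expectation.

\begin{proposition}\label{prop:LY}
Suppose that $\Re k_x^1>|\Im k_x^\perp|$ for all $x$. Then $Z(k)\neq0$, and
\begin{equation}\label{eq:pick}
 \Re\,\langle s_x+i\nu\cdot\tau_x\rangle_k\geq0\qquad\text{for all $x\in V$ and all $\nu\in\R^{N-1}$ with $|\nu|\leq1$.}
\end{equation}
\end{proposition}

We call this set of fields the \emph{tube}. By continuity, \eqref{eq:pick} also holds at the points of its closure where $Z\neq0$.

A real homogeneous polynomial $p$ is \emph{hyperbolic} in the direction $e$ if $p(e)\neq0$ and $\lambda\mapsto p(z+\lambda e)$ has only real zeros for each real $z$. It is \emph{strictly} hyperbolic if these zeros are simple for $z\notin\R e$. We use two classical facts.
\begin{itemize}
\item The component $\Gamma(p)$ of $e$ in $\{p\neq0\}$ is a convex cone. For $a\in\Gamma(p)$, the polynomial $p$ is hyperbolic in the direction $a$, and $\partial_ap(e)/p(e)>0$. In particular $p$ has no zero with imaginary part in $\Gamma(p)$~\cite{Garding}.
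\item Strict hyperbolicity is an open condition, and every hyperbolic polynomial is a limit of strictly hyperbolic ones~\cite{Nuij}.
\end{itemize}

\begin{lemma}\label{lem:heat}
Let $p(y,w)$ be hyperbolic on $\R^\ell\times\R$. Let $a_1,\dots,a_N\in\R^\ell\times\{0\}$ be such that $\Gamma(p)$ contains the ellipsoid $\mathcal E:=\{a_1+\sum_{j\geq2}\nu_ja_j:|\nu|\leq1\}$. Put $D:=\partial_{a_1}^2-\sum_{j\geq2}\partial_{a_j}^2$. Then $p_r:=e^{-rw^2D}p$ is hyperbolic in the direction $a_1$ for all $r\geq0$.
\end{lemma}

\begin{proof}
By approximation we may assume that $p$ is strictly hyperbolic. Suppose that there is a first time $r>0$ at which $p_r$ is not strictly hyperbolic. Then $p_r$ is hyperbolic, and for some real $z\notin\R a_1$ the polynomial $\lambda\mapsto p_r(z+\lambda a_1)$ vanishes to order $l\geq2$ at zero. Since $p_r=p$ on $\{w=0\}$, we have $\mathcal E\subset\Gamma(p_r)$, and the last coordinate of $z$ is non-zero. We scale it to one.

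Let $q$ be the homogeneous part of lowest degree of $p_r(z+\cdot\,)$. By Hurwitz's theorem, $q$ has no zero with imaginary part in $\Gamma(p_r)$. Hence $q$ has degree $l$ and is hyperbolic, with $\mathcal E\subset\Gamma(q)$. Multiply $p$ by a constant so that $q(a_1)=1$. As $\delta\to0$,
\[
 \delta^{-l}p_{r-\delta^2}(z+\delta\lambda a_1)\longrightarrow(e^Dq)(\lambda a_1)=\lambda^l+Dq(a_1)\lambda^{l-2}+\cdots .
\]
The zeros of the limit are real and sum to zero. Therefore $Dq(a_1)\leq0$.

On the other hand, for $j\geq2$ write $q(a_1+ua_j)=\prod_{i=1}^l(1+u\lambda_{ij})$ with $\lambda_{ij}$ real, and put $g_j:=\partial_{a_j}q(a_1)=\sum_i\lambda_{ij}$. Then
\[
 \partial_{a_j}^2q(a_1)=g_j^2-\sum_i\lambda_{ij}^2\leq(1-1/l)g_j^2 .
\]
The derivative of $q$ at $a_1$ is positive in every direction of $\mathcal E$. That is, $l+\nu\cdot g>0$ whenever $|\nu|\leq1$, so $|g|<l$. Thus $Dq(a_1)\geq l(l-1)-(1-1/l)|g|^2>0$, a contradiction.
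\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LY}]
Write $k_x=(-iy_x^1,y_x^\perp)$. The tube becomes $\{\Im y\in\Gamma\}$, where $\Gamma:=\{y:y_x^1>|y_x^\perp|\text{ for all }x\}$. Let $\mathcal H$ be the set of real polynomials in $y$ whose homogenisation is hyperbolic with a cone containing $\Gamma\times\{0\}$. This set is closed under products, and its members have no zero in the tube.

The Laplace transform of the uniform measure is $\prod_j(1+k_x\cdot k_x/j_j^2)$, where the $j_j$ are the positive zeros of the Bessel function $J_{N/2-1}$. That of a frozen spin is
\[
 \cos\big(\sqrt{1-|t_x|^2}\,y_x^1\big)\lim_{l\to\infty}\Big(1+\frac{y_x^1+t_x\cdot y_x^\perp}l\Big)^l\Big(1-\frac{y_x^1}l\Big)^l .
\]
Expand the cosine as an infinite product and truncate all products. We find that the Laplace transform $F$ of $\prod_x\rho_x$ is a locally uniform limit of polynomials $F_l\in\mathcal H$ with $|F_l|\leq e^{C|k|}$, for a constant independent of $l$.

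Consider the operator
\[
 \mathcal G:=\prod_{\{x,x'\}}\exp\big(\tfrac12J_{xx'}(\nabla_{k_x}+\nabla_{k_{x'}})^2\big).
\]
It is a Gaussian convolution, so $\mathcal GF_l\to\mathcal GF$ locally uniformly. Since $\frac12|\sigma_x+\sigma_{x'}|^2=1+\sigma_x\cdot\sigma_{x'}$, the function $\mathcal GF$ is a positive multiple of $Z$.

In the variables $y$, each factor of $\mathcal G$ is $e^{-J_{xx'}D/2}$, where $a_j$ is the sum of the $j$-th basis vectors at $x$ and $x'$. The corresponding ellipsoid lies in $\overline\Gamma$. Add a small element of $\Gamma$ to $a_1$, apply Lemma~\ref{lem:heat}, and pass to the limit. As the terms of top degree are unchanged, this shows that $\mathcal G$ preserves $\mathcal H$. By Hurwitz's theorem, $Z$ has no zero in the tube.

Finally, for $\Re u\geq0$, adding $u(1,i\nu)$ to $k_x$ keeps $k$ in the tube. As a polynomial in $u$, $\mathcal GF_l$ therefore has all its zeros in $\{\Re u<0\}$. Its logarithmic derivative at $u=0$ thus has non-negative real part. Letting $l\to\infty$ gives~\eqref{eq:pick}.
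\end{proof}

\section{The reference Gibbs measure}

In this section and the next, $h=0$ and $\chi(\beta)<\infty$. We first turn finite susceptibility into exponential decay. The method is that of Aizenman and Simon~\cite{AS}, with~\eqref{eq:pick} in place of their correlation inequality.

\begin{lemma}\label{lem:reference}
There is a translation-invariant Gibbs measure $\mu$ with $G_{xy}:=\mu[s_xs_y]\leq Ce^{-c|x-y|}$. It is a local limit of zero-field ferromagnets without frozen spins.
\end{lemma}

\begin{proof}
\emph{Summability.} Consider the model on a large torus in a small field $h'>0$. By convexity, as the torus grows,
\[
 \limsup\,\langle s_0\rangle\leq(\ff(\beta,2h')-\ff(\beta,0))/h'\leq Ch'.
\]
Integration by parts along the global rotation in the first two coordinates gives
\[
 \langle s_0\rangle=h'\sum_x\langle\sigma_0^2\sigma_x^2\rangle,\qquad
 \langle\sigma_0^1\sigma_y^1-\sigma_0^2\sigma_y^2\rangle=h'\sum_x\langle\sigma_0^2\sigma_x^2\sigma_y^1\rangle .
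\]
Given everything except the signs of the second coordinates, $\sigma_0^2\sigma_x^2$ has non-negative mean, by Griffiths' first inequality. The second expression is therefore at most $\langle s_0\rangle$. Hence, for every finite $\Delta$,
\[
 \sum_{y\in\Delta}\langle\sigma_0\cdot\sigma_y\rangle\leq N\langle s_0\rangle/h'+|\Delta|\langle s_0\rangle.
\]
Apply a uniformly random element of $O(N)$ to all spins. The result is a marginal of a zero-field ferromagnet with one extra vertex, coupled to every site with strength $h'$. Along subsequences, let the torus grow and then let $h'\to0$. The limit $\mu$ is a translation-invariant Gibbs measure with $\sum_yG_{0y}<\infty$.

\emph{A four-point bound.} We work first in a zero-field ferromagnet without frozen spins, and use the same letter $G$. Put $\psi_x:=\sigma_x^1+i\sigma_x^2$ and $\Pi(au|bv):=\langle\sigma_a^1\sigma_u^1\sigma_b^2\sigma_v^2\rangle$. Expanding the density in monomials shows that $\Pi\geq0$. By $O(N)$ invariance,
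\[
 \langle\psi_a\psi_b\bar\psi_u\bar\psi_v\rangle=4\Pi(au|bv)+4\Pi(av|bu)\geq0.
\]
Let $U:=-i(\bar\psi_u+\bar\psi_v)$. Rotation invariance gives $\langle e^U\rangle=1$. For $\delta\geq0$, the exponent $U+\delta\psi_b$ corresponds to a field in the closure of the tube. So for small $\delta\geq0$, the real part of $\langle\psi_ae^{U+\delta\psi_b}\rangle/\langle e^{U+\delta\psi_b}\rangle$ is non-negative by~\eqref{eq:pick}. It vanishes at $\delta=0$. Differentiating there gives $\frac12\langle\psi_a\psi_bU^2\rangle\geq\langle\psi_aU\rangle\langle\psi_bU\rangle$, and hence
\begin{equation}\label{eq:four}
 \Pi(au|bv)\leq(G_{au}+G_{av})(G_{bu}+G_{bv}).
\end{equation}
This inequality and the positivity of $\Pi$ pass to $\mu$.

\emph{Exponential decay.} Let $E_r$ be the set of edges $uv$ with $u\in\Lambda_r$ and $v\notin\Lambda_r$, and let $b\notin\Lambda_r$. Integrate $\sigma_0^2\sigma_b^1$ by parts along the rotation of the spins in $\Lambda_r$. With~\eqref{eq:four}, this gives
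\[
 G_{0b}=\beta\sum_{uv\in E_r}\big(\Pi(0u|bv)-\Pi(0v|bu)\big)\leq2\beta\sum_{uv\in E_r}(G_{0u}+G_{0v})\max_{x\in\Lambda_{r+1}}G_{xb}.
\]
By summability, the factor in front of the maximum is at most $1/2$ for some $r$. Iterating the inequality gives exponential decay.
\end{proof}

\section{Spatial mixing of the Gibbs measure}\label{sec:mixing}

\subsection{Clusters and admissible boundary weights}
We use the Fortuin--Kasteleyn representation of the signs~\cite{Wolff,CampbellChayes}. Given the spins, open each edge $xy$ independently with probability $(1-e^{-2\beta s_xs_y})_+$, and let $\omega$ be the set of open edges. Given $\tau$, the weight of $\omega$ is proportional to
\begin{equation}\label{eq:FK}
 2^{\#\{\text{clusters without a fixed spin}\}}\prod_{xy\in\omega}\big(e^{2\beta|s_xs_y|}-1\big),
\end{equation}
provided that no two fixed spins of opposite sign are connected. Clusters without a fixed spin have independent fair signs. A positive longitudinal field can be represented by edges to a ghost spin fixed at $e_1$.

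For a box $\Delta$, let $S$ be the set of its sites that have a neighbour outside $\Delta$. For a function $W$ of $\sigma|_S$, let $\mu^W_{\Delta,t}$ be the free-boundary measure on $\Delta$, with the spins of $B\cap\Delta$ frozen at $t$, reweighted by $W$. Connections under this measure use only the edges inside $\Delta$.

\begin{definition}[Admissible weight]
A weight is \emph{admissible} if it has the form
\[
 W=\exp\Big(\sum_{x\in S}k_x\cdot\sigma_x\Big)\prod_{j=1}^p\Big(1+e^{-2\sum_{x\in S}b_x^js_x}\Big)
\]
with $p\leq2d|S|$, real fields $|k_x|\leq2d\beta$, and $b_x^j\geq0$ such that $\sum_jb_x^j\leq k_x^1$.
\end{definition}

These weights arise from the following \emph{Markov property}. Let $\mathcal F_\Delta$ be generated by $\tau$ outside $\Delta$ and by $\omega$ on the edges with no endpoint in $\Delta$. Call the clusters of these edges \emph{outer clusters}. Suppose that the outer clusters adjacent to $\Delta$ are finite and contain no fixed spin of negative sign. Then, given $\mathcal F_\Delta$ and the frozen values, the law in $\Delta$ is $\mu^W_{\Delta,t}$ for an admissible $W$. Indeed, sum over the signs of the adjacent outer clusters $C_1,\dots,C_p$ that contain no fixed spin. This gives
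\[
 k_x=\beta\sum_{y\sim x,\ y\notin\Delta}(|s_y|,\tau_y),\qquad b_x^j=\beta\sum_{y\sim x,\ y\in C_j}|s_y|.
\]

An edge at $x$ is open with probability at most $2\beta|s_x|$. Under any law of the spins in $\Lambda_m$, with $m\geq2$, we therefore have for every $\eta>0$
\begin{equation}\label{eq:amplitude}
 \PP[0\leftrightarrow S]\leq\PP[0\leftrightarrow z\text{ and }|s_0|,|s_z|\geq\eta\text{ for some }z\in S]+4d\beta\eta|\Lambda_m|.
\end{equation}
In a zero-field ferromagnet, $\langle s_0s_z\rangle=\langle|s_0s_z|\mathbf 1_{0\leftrightarrow z}\rangle$. So for the measure $\mu$ of Lemma~\ref{lem:reference}, the first term in~\eqref{eq:amplitude} is at most $\eta^{-2}\sum_{z\in S}G_{0z}$. Optimising over $\eta$ gives
\begin{equation}\label{eq:decay}
 \mu[0\leftrightarrow S\text{ in }\Lambda_m]\leq Ce^{-cm}.
\end{equation}
In particular all clusters are $\mu$-almost surely finite, and the Markov property applies to $\mu$.

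\subsection{Harnack's inequality in the boundary condition}
Put $J_*:=2d\beta+1$ and $\kappa:=4J_*$. For an admissible $W$, define
\[
 W_\lambda:=\exp\Big(\sum_{x\in S}\big((1-\lambda)k_x+\lambda J_*e_1\big)\cdot\sigma_x\Big)\prod_{j=1}^p\Big(1+(1-\lambda)e^{-2\sum_{x\in S}b_x^js_x}\Big).
\]
Then $W_0=W$, while $W_1=\exp(J_*\sum_{x\in S}s_x)$ is the same for every $W$. Also,
\begin{equation}\label{eq:close}
 |\log(W_\lambda/W)|\leq C\lambda|S|\qquad\text{for }\lambda\in[0,1/2].
\end{equation}

\begin{lemma}\label{lem:harnack}
Let $H:=\sum_{x\in A}\sigma_x$ for a non-empty set $A\subset\Delta$. Let $a\in i\R\times\R^{N-1}$ with $|a|\leq1/(2|A|)$, and let $\xi=(1,i\nu)$ with $\nu$ real and $|\nu|\leq1$. Put
\[
 \Phi(\lambda):=\frac{\mu^{W_\lambda}_{\Delta,t}[(\xi\cdot H)e^{a\cdot H}]}{\mu^{W_\lambda}_{\Delta,t}[e^{a\cdot H}]}.
\]
Then, for $\lambda\in(0,1]$,
\[
 \lambda^\kappa\Re\Phi(1)\leq\Re\Phi(\lambda)\leq\lambda^{-\kappa}\Re\Phi(1),\qquad|\Phi(\lambda)-\Phi(1)|\leq\lambda^{-\kappa}\Re\Phi(1).
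\]
The same holds if a site outside $A\cup S$ is deleted from $\Delta$.
\end{lemma}

\begin{proof}
Consider $\mathcal U:=\{\lambda\in\CC:|1-\lambda|<1,\ \Re\lambda>J_*|\Im\lambda|\}$. Add $p$ auxiliary frozen spins with values $\pm e_1$. Couple the $j$-th of them to $x$ with strength $b_x^j$, and give it the longitudinal field $-\frac12\log(1-\lambda)$. Put the field
\[
 \Big(k_x^1-\sum_jb_x^j+\lambda(J_*-k_x^1),\ (1-\lambda)k_x^\perp\Big)
\]
at each $x\in S$. Summing over the auxiliary spins gives a non-zero multiple of $W_\lambda$. For $\lambda=1$, no auxiliary spins are needed.

Since $J_*-k_x^1\geq1$, these fields satisfy the tube condition for $\lambda\in\mathcal U$. Adding $a$ on $A$ does not affect that condition. After adding a small field $\delta e_1$ everywhere, Proposition~\ref{prop:LY} applies. Now let $\delta\to0$. For real $\lambda\in(0,1]$, the denominator of $\Phi$ has modulus at least $2-e^{1/2}>1/3$, because $|a\cdot H|\leq1/2$. By Hurwitz's theorem, the limiting partition function has no zero in $\mathcal U$. Hence $\Phi$ extends holomorphically to $\mathcal U$, with $\Re\Phi\geq0$ by~\eqref{eq:pick}.

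For $\lambda\in(0,1]$, the set $\mathcal U$ contains the open disc of radius $\lambda/(2J_*)$ around $\lambda$. The Schwarz lemma gives $|\Phi'(\lambda)|\leq(\kappa/\lambda)\Re\Phi(\lambda)$. Integrating this inequality proves all three bounds.
\end{proof}

\subsection{Connection probabilities}

\begin{lemma}\label{lem:compare}
For $m\geq2$, any frozen values $t$, and any admissible weights $W,W'$ on $\Lambda_m$,
\[
 \mu^W_{\Lambda_m,t}[0\leftrightarrow S]\leq m^C\mu^{W'}_{\Lambda_m,t}[0\leftrightarrow S]^{1/3}.
\]
\end{lemma}

\begin{proof}
We drop the subscripts. Apply Lemma~\ref{lem:harnack} to both weights, with $A=\{0\}$, $a=0$, $\nu=0$ and $\lambda=1/(2|S|)$. Since $W_1=W_1'$,
\[
 \mu^{W_\lambda}[s_0]\leq\lambda^{-2\kappa}\mu^{W'_\lambda}[s_0]\leq\lambda^{-2\kappa}\mu^{W'_\lambda}[0\leftrightarrow S].
\]
In the ferromagnet that represents $W_\lambda$, all longitudinal fields are non-negative, and those on $S$ are at least $\lambda$. Condition on $\tau$ and on its clusters, including the edges to the auxiliary spins. The sign of every cluster then has non-negative mean. This mean is at least $\tanh(\lambda|s_z|)$ if the cluster contains $z\in S$. So~\eqref{eq:amplitude} gives, for $\eta\in(0,1]$,
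\[
 \mu^{W_\lambda}[0\leftrightarrow S]\leq\frac{\mu^{W_\lambda}[s_0]}{\eta\tanh(\lambda\eta)}+4d\beta\eta|\Lambda_m|.
\]
By~\eqref{eq:close}, replacing $W_\lambda,W'_\lambda$ by $W,W'$ changes probabilities by bounded factors. Hence $\mu^W[0\leftrightarrow S]\leq m^C(\eta^{-2}\mu^{W'}[0\leftrightarrow S]+\eta)$. Now optimise over $\eta$.
\end{proof}

Call a site $x$ \emph{long} if its cluster inside $x+\Lambda_m$ reaches the boundary layer $S$ of that box. Define
\[
 \theta_x(t):=\sup_{W\text{ admissible}}\mu^W_{x+\Lambda_m,t}[x\text{ is long}].
\]
Given $\tau|_B$, the restriction of $\mu$ to $x+\Lambda_m$ is a mixture of measures with admissible weights. Lemma~\ref{lem:compare}, Jensen's inequality and~\eqref{eq:decay} therefore give a constant $c_0>0$ such that $\mu[\theta_x(\tau|_B)]\leq Ce^{-2c_0m}$, uniformly in $B$ and $x$. We call $t$ \emph{regular} if
\begin{equation}\label{eq:regular}
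 \theta_x(t)\leq e^{-c_0m}\qquad\text{whenever }x+\Lambda_m\subset\Lambda_{2n}.
\end{equation}
Since $n$ is polynomial in $m$, Markov's inequality and a union bound prove Lemma~\ref{lem:mixing}(1).

\subsection{Admissible boundary weights}
Next we pass from connections to the full law of the central spin. Let $\pi_t$ be the law of $\sigma_0$ under $\mu^{W_1}_{\Lambda_n,t}$.

\begin{lemma}\label{lem:admissible}
If $t$ is regular and $W$ is admissible on $\Lambda_n$, then $\mu^W_{\Lambda_n,t}[\sigma_0\in\cdot\,]\geq(1-Ce^{-cm})\pi_t$.
\end{lemma}

\begin{proof}
Let $H:=\sum_{x\sim0}\sigma_x$. Let $\tilde\mu^\lambda$ be the measure with weight $W_\lambda$ in which the origin is deleted, and put $L_\lambda(a):=\tilde\mu^\lambda[e^{a\cdot H}]$. Under $\mu^{W_\lambda}_{\Lambda_n,t}$, the density of $\sigma_0$ at $v$ with respect to its a priori measure is proportional to $L_\lambda(\beta v)\geq e^{-2d\beta}$. It therefore suffices to prove that
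\begin{equation}\label{eq:laplace}
 |L_0(a)-L_1(a)|\leq Ce^{-cm}\qquad\text{for }|a|\leq\beta.
\end{equation}

Under $\mu^{W_1}_{\Lambda_n,t}$, no neighbour of the origin is connected to $S$, except with probability $2de^{-c_0m}$. This follows from the Markov property and~\eqref{eq:regular}. Flipping the clusters of these neighbours shows that the law of $H$ is invariant under $H^1\mapsto-H^1$, up to an error $Ce^{-c_0m}$ in total variation. Deleting the origin reweights this law by a function that is even in $H^1$ and bounded above and below. So the same is true under $\tilde\mu^1$.

Take $a$ and $\xi$ as in Lemma~\ref{lem:harnack}, so that $\Phi(\lambda)=\partial_\xi\log L_\lambda(a)$. The reflection sends $e^{a\cdot H}$ to its conjugate, and $\xi\cdot H$ to minus its conjugate. For an exactly invariant law, $\Phi(1)$ would thus be purely imaginary. Its denominator has modulus at least $1/3$, so $\Re\Phi(1)\leq Ce^{-c_0m}$. Lemma~\ref{lem:harnack} and~\eqref{eq:close}, with $\lambda=e^{-c_0m/(2\kappa)}$, now give
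\begin{equation}\label{eq:derivative}
 |\partial_\xi\log L_0(a)-\partial_\xi\log L_1(a)|\leq C\lambda^{-\kappa}e^{-c_0m}+C\lambda|S|\leq Ce^{-cm}.
\end{equation}

The vectors $\xi$ span $\CC^N$, and $L_0(0)=L_1(0)=1$. Integrating~\eqref{eq:derivative} gives the bound in~\eqref{eq:laplace} for $a$ in a fixed small cube of $i\R\times\R^{N-1}$.

To extend it, recall the two-constants theorem. If a holomorphic function on a planar domain is bounded by $1$, and by $\delta$ on a segment in the domain, then it is bounded by $\delta^\gamma$ on any compact subset, where $\gamma>0$ depends only on the geometry. The function $L_0-L_1$ is entire and bounded by $2e^{2d|a|}$. Applying the theorem in each of the $N$ variables in turn proves~\eqref{eq:laplace}.
\end{proof}

\subsection{Arbitrary boundary conditions}
Boundary spins with a negative longitudinal part are not covered by the Lee--Yang theorem. We show that their clusters stay near the boundary. The idea is to cut these clusters along a layer where they are thin, in the spirit of uniqueness proofs in Pirogov--Sinai theory~\cite{Zahradnik}.

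Fix $\zeta$. Let $\partial^\pm$ be the set of outer neighbours $y$ of $\Lambda_{2n}$ with $\pm\zeta_y^1>0$. Let $\calC$ be the set of sites connected to $\partial^-$ by open edges meeting $\Lambda_{2n}$.

\begin{lemma}\label{lem:erosion}
If $m$ is large and $t$ is regular, then $\mu^\zeta_{\Lambda_{2n},t}[\calC\cap\Lambda_{n+1}\neq\emptyset]\leq Ce^{-cm}$.
\end{lemma}

\begin{proof}
Let $P$ be the law of $(\tau,\omega)$ for the boundary condition $(|\zeta^1|,\zeta^\perp)$. By~\eqref{eq:FK}, the law for $\zeta$ is $P[\,\cdot\,|D]$, where $D:=\{\calC\cap\partial^+=\emptyset\}$. Recall that $E_r$ is the set of edges leaving $\Lambda_r$. For $n<r\leq2n$, define
\begin{itemize}
\item $q_r$, the number of open edges of $E_r$ with endpoints in $\calC$;
\item $X_r$, the number of long sites in $\Lambda_{r-m}$;
\item $D_r:=D\cap\{\calC\cap\Lambda_r=\emptyset\}$.
\end{itemize}
The event $D_r$ is $\mathcal F_{\Lambda_{r-1}}$-measurable, while $X_r$ depends only on the edges inside $\Lambda_{r-1}$.

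\emph{Long sites are rare behind a cut.} If $X_r\geq(4m)^dq$, then there are $q$ long sites whose boxes $x+\Lambda_m$ are disjoint and contained in $\Lambda_{r-1}$. Under $P$ no fixed spin is negative, so the Markov property applies to each of these boxes in turn. By~\eqref{eq:regular},
\begin{equation}\label{eq:rare}
 P[X_r\geq(4m)^dq\mid D_r]\leq\big(|\Lambda_{2n}|e^{-c_0m}\big)^q.
\end{equation}

\emph{Cutting is cheap.} On $D\cap\{q_r=q\}$, close the $q$ edges counted by $q_r$. The new configuration lies in $D_r$ and has the same value of $X_r$. It has at most $|E_r|^q$ preimages. By~\eqref{eq:FK}, its weight is at least $e^{-2\beta q}$ times that of each preimage. Since $D_r\subset D$, we deduce from~\eqref{eq:rare} that
\[
 P[q_r=q,\ X_r\geq(4m)^dq\mid D]\leq\big(e^{2\beta}|E_r||\Lambda_{2n}|e^{-c_0m}\big)^q.
\]
Sum over $r$ and $q\geq1$. Except with conditional probability $Ce^{-cm}$, no $r\in(n,2n]$ satisfies
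\begin{equation}\label{eq:thin}
 q_r\geq1\qquad\text{and}\qquad X_r\geq(4m)^dq_r.
\end{equation}

\emph{A deep cluster has a thin layer.} Suppose that $\calC$ meets $\Lambda_{n+1}$, so that $q_r\geq1$ for all $r\in(n,2n]$. Put $w:=m^{d+1}$, and choose $r$ in this range to minimise $2^{(2n-r)/w}q_r$. Comparison with $r=2n$ gives $2n-r\leq w\log_2|E_{2n}|$. As $n=mw$, this implies $r-w>n$ for large $m$. By minimality, $q_{r'}\geq q_r/2$ for all $r'\in[r-w,r]$. Every site of $\calC\cap\Lambda_{r-m}$ is long, so for large $m$
\[
 X_r\geq\frac1{2d}\sum_{r'=r-w}^{r-m}q_{r'}\geq\frac{w-m}{4d}\,q_r\geq(4m)^dq_r .
\]
Thus~\eqref{eq:thin} holds for this $r$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mixing} for $h=0$]
Item (1) was proved after~\eqref{eq:regular}. The event $\{\calC\cap\Lambda_{n+1}=\emptyset\}$ is $\mathcal F_{\Lambda_n}$-measurable. On it, no outer cluster adjacent to $\Lambda_n$ contains a negative fixed spin. The conditional law in $\Lambda_n$ is then $\mu^W_{\Lambda_n,t}$ for an admissible $W$. Item (2) follows from Lemmas~\ref{lem:admissible} and~\ref{lem:erosion}, after decreasing $c$.
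\end{proof}

\section{The model in a non-zero field}

\begin{proof}[Proof of Lemma~\ref{lem:mixing} for $h\neq0$]
By symmetry we may assume that $h>0$. Let $\mu$ be any translation-invariant Gibbs measure. Include the field in all measures of Section~\ref{sec:mixing}, and represent it by a ghost edge at each site. The ghost edge at $x$ is regarded as located at $x$, and the ghost belongs to $\partial^+$. The Markov property is unchanged. Two estimates need new proofs.

\emph{The bound~\eqref{eq:regular} holds for every $t$.} We now call $x$ long if its cluster inside $x+\Lambda_m$ reaches the boundary layer and has no open ghost edge. Condition on $\tau$ and on all other edges. By~\eqref{eq:FK}, a lattice edge at $y$ is open with probability at most $2\beta|s_y|$, and the ghost edge at $y$ is open with probability at least $\tanh(h|s_y|)$.

Consider the self-avoiding paths of $m-1$ edges from $x$ in which at least half of the edges start at a site with $|s_y|<\eta$. The probability that one of them is open is at most $(4d)^m(2\beta\eta)^{(m-1)/2}$. This is exponentially small for a small fixed $\eta$. If none is open and the cluster of $x$ reaches the boundary layer, then it contains at least $(m-1)/2$ sites with $|s_y|\geq\eta$. Their ghost edges are all closed with conditional probability at most $(1-\tanh(h\eta))^{(m-1)/2}$.

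So for a suitable $c_0$ and large $m$, every $t$ is regular. On $D$ the set $\calC$ has no open ghost edge, so its sites in $\Lambda_{r-m}$ are long in the new sense. The proof of Lemma~\ref{lem:erosion} therefore applies as it stands.

\emph{The left side of~\eqref{eq:derivative} is at most $Ce^{-cm}$.} Following~\cite{PL}, we vary the bulk field $h'$. Fix $\lambda\in\{0,1\}$, and $a$ and $\xi$ as before. By Proposition~\ref{prop:LY} and Hurwitz's theorem, used as in Lemma~\ref{lem:harnack}, the function $h'\mapsto\partial_\xi\log L_\lambda(a)$ is holomorphic on $\{\Re h'>0\}$ and has non-negative real part. It is bounded by $C$ at $h'=1$. Hence it is bounded on compact subsets of the half-plane, uniformly in $m$, $t$ and $W$.

As $h'\to+\infty$, the variance of a single spin given its neighbours tends to zero, uniformly over the neighbours and over frozen and unfrozen spins. This variance bounds the Lipschitz constant of the single-site law as a function of the local field, for the Wasserstein distance. Thus Dobrushin's contraction condition~\cite{Dobrushin} holds for $h'$ in some interval $[h_0,2h_0]$. For such $h'$, the mean of a Lipschitz function of $H$ depends on the spins in $S$ by at most $Ce^{-cn}$. So the left side of~\eqref{eq:derivative} is at most $Ce^{-cn}$ on this interval. The two-constants theorem gives the same bound at $h'=h$, with a smaller $c$.

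The remainder of the proof of Lemma~\ref{lem:admissible} uses only this bound. Lemma~\ref{lem:mixing} then follows from Lemmas~\ref{lem:admissible} and~\ref{lem:erosion} as before.
\end{proof}

\end{document}
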